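\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}
\title[Discrete restriction for arbitrary finite sets]{Discrete restriction for arbitrary finite subsets of a uniformly convex hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider exponential sums with $N$ arbitrary frequencies on a positively curved hypersurface in $\R^{n+1}$, such as the sphere. In every dimension, we prove the discrete restriction estimate at the critical exponent $2+4/n$ with a loss of $N^\epsilon$ and with no separation hypothesis. This follows from an $\ell^2$ decoupling inequality whose constant depends only on the number of caps, and which holds for all uniformly convex $C^{1,1}$ graphs. Ranges of scales in which the frequency set does not branch are handled by adapting an almost-orthogonality principle of Kim and Pramanik for maximal directional Hilbert transforms. We give applications to additive energies and to flat tori.
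\end{abstract}
\maketitle

\section{Introduction}
Exponential sums with frequencies on a curved hypersurface govern periodic Strichartz estimates, eigenfunction bounds on tori and many counting problems. This article studies such sums when nothing is known about the frequencies except their number.

Let $S\subset\R^{n+1}$ be a compact $C^2$ hypersurface with positive definite second fundamental form. For a set $X\subset S$ of cardinality $N$ and a ball $B$, we write
\begin{equation}\label{def-F}
F(x)=\sum_{\zeta\in X}c_\zeta e^{2\pi i\zeta\cdot x},\qquad \norm{F}_{L^p_\#(B)}=\Bigl(\frac1{|B|}\int_B|F|^p\Bigr)^{1/p}.
\end{equation}
The critical exponent is
\[p_n:=2+\frac4n.\]
Bourgain and Demeter \cite{BD} showed that if $X$ is $\rho$-separated and $B$ has radius at least $\rho^{-2}$, then
\begin{equation}\label{BD-bound}
\norm{F}_{L^{p_n}_\#(B)}\le C_\epsilon\,\rho^{-\epsilon}\norm{c}_{\ell^2}.
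\end{equation}
The separation $\rho$ can be arbitrarily small compared with $1/N$, and then \eqref{BD-bound} says nothing. This suggests two questions.
\begin{itemize}
\item \emph{Question 1:} Can $\rho^{-\epsilon}$ be replaced by $N^\epsilon$ in \eqref{BD-bound}?
\item \emph{Question 2:} Can the loss in the underlying decoupling inequality be measured by the number of caps, instead of their size?
\end{itemize}
Bourgain and Demeter answered Question 1 for the paraboloid in $\R^3$. For the other paraboloids and for spheres they posed several of its consequences as open problems, in the language of additive energy. We answer both questions affirmatively in all dimensions.

\subsection{Main results}
\subsubsection{Arbitrary frequency sets}
\begin{theorem}\label{thm:discrete}
Let $n\ge1$, let $S$ be as above, and let $2\le p<\infty$ and $\epsilon>0$. There is a constant $C=C(S,p,\epsilon)$ such that, for every $X\subset S$ of cardinality $N$,
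\begin{equation}\label{main-bound}
\norm{F}_{L^p_\#(B)}\le CN^\epsilon\bigl(1+N^{\frac12-\frac{n+2}{np}}\bigr)\norm{c}_{\ell^2}
\end{equation}
for all sufficiently large balls $B$. If $X$ is $\rho$-separated, $\rho\le1$, then any radius at least $\rho^{-2}$ suffices.
\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item The exponent of $N$ is sharp up to $\epsilon$, as lattice points on a paraboloid show. At $p=p_n$ the factor $N^\epsilon$ cannot in general be replaced by a constant \cite{Bo}.
\item For $n\ge3$ we have $2<p_n<4$, so the critical estimate is not a count of solutions to a system of equations.
\end{enumerate}

\subsubsection{Decoupling into $N$ caps}
Fix $\kappa\ge1$. A \emph{$\kappa$-convex set} is a finite set $\Lambda\subset\R^n$, together with maps $\varphi:\Lambda\to\R$ and $v:\Lambda\to\R^n$, such that for all $\xi,\xi'\in\Lambda$,
\begin{equation}\label{convex}
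\begin{gathered}
\kappa^{-1}|\xi'-\xi|^2\le\varphi(\xi')-\varphi(\xi)-v(\xi)\cdot(\xi'-\xi)\le\kappa|\xi'-\xi|^2,\\
|v(\xi')-v(\xi)|\le\kappa|\xi'-\xi|.
\end{gathered}
\end{equation}
For example, let $\varphi$ be a $C^{1,1}$ function on a convex domain, bounded or not, with $2\kappa^{-1}I\le D^2\varphi\le\kappa I$ almost everywhere. Then every finite subset of the domain is $\kappa$-convex, with $v=\nabla\varphi$. Define the caps
\[\theta(\xi,\delta):=\bigl\{(\omega,\tau)\in\R^n\times\R:\ |\omega-\xi|\le\delta,\ |\tau-\varphi(\xi)-v(\xi)\cdot(\omega-\xi)|\le\delta^2\bigr\}.\]
A \emph{family at scale $\delta$} consists of a $4\delta$-separated $\kappa$-convex set $\Lambda$ and Schwartz functions $f_\xi$, $\xi\in\Lambda$, with Fourier support in $\theta(\xi,\delta)$. For $A\subset\R^n$ we set $f_A:=\sum_{\xi\in\Lambda\cap A}f_\xi$.

\begin{theorem}\label{thm:dec}
Let $n\ge1$, $2\le p\le p_n$ and $\epsilon>0$. There is a constant $C=C(n,p,\kappa,\epsilon)$ such that every family with $\#\Lambda=N$, at any scale $\delta>0$, satisfies
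\[\norm{f_\Lambda}_{L^p(\R^{n+1})}\le CN^\epsilon\Bigl(\sum_{\xi\in\Lambda}\norm{f_\xi}_{L^p(\R^{n+1})}^2\Bigr)^{1/2}.\]
\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item On a bounded domain $N\les\delta^{-n}$, so Theorem \ref{thm:dec} contains the decoupling theorem of \cite{BD} for positively curved hypersurfaces.
\item The usual passage from the paraboloid to other surfaces uses a number of quadratic approximations that grows as $\delta\to0$. It therefore does not preserve bounds in terms of $N$. We work with \eqref{convex} directly, and no quadratic approximation is needed or available.
\item Suppose only that each ball of radius $\delta$ contains $O(1)$ points of $\Lambda$, and that $f_\xi$ has Fourier support in $\theta(\xi,O(\delta))$. We call this a \emph{loose family} at scale $\delta$. It splits into $O(1)$ families at a comparable scale, so every decoupling bound for families extends to it.
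\end{enumerate}

\subsubsection{An almost-orthogonality principle}
Given a family, let $\Lambda_1,\dots,\Lambda_r$ be a partition of $\Lambda$. Let $O_j\subset\R^n$ be a closed cube containing the $4\kappa\operatorname{diam}(\Lambda_j)$-neighbourhood of $v(\Lambda_j)$. Let $E$ be the largest number of the cubes $O_j$ that meet a single hyperplane of $\R^n$.

\begin{theorem}\label{thm:ortho}
For $2<p<\infty$ there are $\sigma\in(0,\frac12]$ and $C$, depending only on $n$ and $p$, such that
\[\Bigl\|\sum_j|f_{\Lambda_j}|^2\Bigr\|_{p/2}\le\sum_{\xi\in\Lambda}\norm{f_\xi}_p^2+CE^\sigma r^{1-\sigma}\max_j\Bigl(\norm{f_{\Lambda_j}}_p^2+\sum_{\xi\in\Lambda_j}\norm{f_\xi}_p^2\Bigr).\]
\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item This is modelled on the almost-orthogonality principle of Kim and Pramanik \cite{KP}. They observe that the difference of two Hilbert transforms with directions in one cell is Fourier supported in a union of hyperplanes, and that the overlap of these unions is a crossing number. The off-diagonal part of $|f_{\Lambda_j}|^2$ lives on sets of the same form.
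\item The triangle inequality gives $r$ in place of $E^\sigma r^{1-\sigma}$. The gain involves no length scale, which is why it is useful here.
\item Related observations on difference sets appear in \cite{CDW1} for curves and in \cite{JW} for algebraic surfaces. Separating the diagonal part of a square function is also the starting point of the high-low method \cite{GMW}.
\end{enumerate}

\subsection{Literature review}
For the paraboloid in $\R^3$ and sufficiently large balls, \eqref{main-bound} was deduced in \cite{BD} from the bound of Pach and Sharir \cite{PS} on repeated angles. Herr and Kwak \cite{HK} obtained the sharp logarithmic form of the corresponding Strichartz estimate on the square two-torus. Decoupling for Cantor subsets of the parabola was studied in \cite{Cantor}.

The case $n=1$ has recently been settled. Cushman, Demeter and Wu proved the near optimal three-fold energy bound on every strictly convex curve \cite{CDW1}, and decoupling with an $N^\epsilon$ loss for arbitrary partitions of the parabola \cite{CDW2}. They call such estimates \emph{diameter-free}. Du \cite{Du} removed the loss in parabola decoupling for $p<6$.

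For $n=2$, Jing and Wu \cite{JW} used polynomial partitioning to prove the near diagonal energy bound on algebraic surfaces. This answered the question of \cite{BD} for the two-sphere. Hu \cite{Hu} studied energies on more general varieties of bounded degree. These arguments rely on even exponents and, beyond curves, on algebraic structure. We know of no result in the literature that gives Theorem \ref{thm:discrete} at the critical exponent for $n\ge3$, or for general non-algebraic $S$ when $n=2$.

Our proof is by contradiction and gives no explicit constants. It also uses uniform convexity. We do not know whether \eqref{main-bound} holds, on sufficiently large balls, for all finite sets in convex position when $n\ge2$.

\subsection{Overview of the proof}
Suppose that the best constant in Theorem \ref{thm:dec} grows like $N^\eta$ with $\eta>0$, and take a sequence of nearly extremal families. For a large parameter $T$, suppose that $\Lambda$ meets about $N^{h(t)}$ cubes of side $2^{-tT}$. Since $T$ may be far larger than $\log N$, we can afford no loss that depends on $T$.

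First we show that $h$ cannot be constant on an interval at a height strictly between $0$ and $1$. Such a plateau lets us pass to a square function, to which Theorem \ref{thm:ortho} applies. Cells that cluster along a hyperplane are treated by induction on the dimension.

Next we show that $h$ cannot increase strictly on an interval. Here we run the Bourgain--Guth reduction \cite{BG} and the ball inflation of Bourgain and Demeter \cite{BD,BD2}, with every loss expressed as a number of cubes. Thus $h$ can only jump from $0$ to $1$.

Finally, we choose $T$ so that the jump occurs at $t=1$. A bilinear argument then cuts an extremal family down to one lying near a plane of smaller dimension. This cannot go on indefinitely.

\subsection{Layout of the paper}
Section \ref{sec:app} derives Theorem \ref{thm:discrete} and further applications from Theorem \ref{thm:dec}. Section \ref{sec:ortho} proves Theorem \ref{thm:ortho}. Sections \ref{sec:ext}--\ref{sec:scale} prove Theorem \ref{thm:dec}. Appendix \ref{sec:appendix} fixes the cutoff $\chi$ and the weights $w_R$ and $\nu_{u,R}$, and collects the standard estimates for them. Implicit constants may depend on $n$, $p$ and $\kappa$.

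\section{Examples and applications}\label{sec:app}
\subsection{Exponential sums: Proof of Theorem \ref{thm:discrete}}
Cover $S$ by finitely many rotated graphs of uniformly convex functions over balls. By the triangle inequality we may assume that $X$ lies in one of them. Let $B$ have centre $x_0$ and radius $R\ge\rho^{-2}$. The functions $c_\zeta e^{2\pi i\zeta\cdot x}\chi((x-x_0)/R)$ form a loose family at scale $\rho$. Theorem \ref{thm:dec} now gives \eqref{main-bound} for $p\le p_n$. For larger $p$, combine the case $p=p_n$ with $\norm{F}_\infty\le N^{1/2}\norm{c}_{\ell^2}$. \qed

\subsection{Additive energies}
Let $\mathbb E_k(X)$ count the solutions of $\zeta_1+\dots+\zeta_k=\zeta_{k+1}+\dots+\zeta_{2k}$ in $X$. Take $c_\zeta=1$ and $p=2k$ in \eqref{main-bound}, and let the radius tend to infinity.

\begin{cor}
If $2k\ge p_n$, then every $X\subset S$ of cardinality $N$ satisfies $\mathbb E_k(X)\le C(S,k,\epsilon)N^{2k-1-\frac2n+\epsilon}$.
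\end{cor}

For $k=2$ this is the exponent conjectured in \cite{BD} for spheres and paraboloids. For algebraic $S$ it should be compared with \cite{JW,Hu}. The point here is that $S$ need not be algebraic.

\subsection{Flat tori}
We give each flat torus its normalized measure.
\begin{cor}
\begin{enumerate}[(a)]
\item Let $u$ be a Laplace eigenfunction on a flat torus of dimension $n+1$, whose eigenvalue has multiplicity $N$. Then $\norm{u}_{p_n}\le C(n,\epsilon)N^\epsilon\norm{u}_2$.
\item Let $u_0$ have at most $N$ nonzero Fourier coefficients on a flat torus $\mathbb T$ of dimension $n$. Then $\norm{e^{it\Delta}u_0}_{L^{p_n}([0,1]\times\mathbb T)}\le C(\mathbb T,\epsilon)N^\epsilon\norm{u_0}_2$.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), dilate the frequencies onto the unit sphere and use Theorem \ref{thm:discrete} with radius tending to infinity. For (b), reverse time and take $\varphi(\xi)=2\pi|\xi|^2$. Choose $\delta\le1$ so that the dual lattice is $4\delta$-separated. Multiply each mode by $\chi(x/R,\delta^2t/2)$. For large $R$ this gives a family at scale $\delta$. Apply Theorem \ref{thm:dec} and use periodicity in $x$.
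\end{proof}

\subsection{Surfaces with vanishing or unbounded curvature}
\begin{cor}
Let $1<q<\infty$, and let $X$ consist of $N$ points on $\{\sum_{i=1}^{n+1}|\zeta_i|^q=1\}$. Then $\norm{F}_{L^{p_n}_\#(B)}\le C(n,q,\epsilon)N^\epsilon\norm{c}_{\ell^2}$ for all sufficiently large balls $B$.
\end{cor}
\begin{proof}
By symmetry and the triangle inequality, assume that $X$ lies on the graph of $\varphi=-(1-s)^{1/q}$, where $s=\sum_{i\le n}\xi_i^q\le n/(n+1)$ and $\xi_i\ge0$. We may also fix the set of vanishing coordinates. Deleting them lowers $n$ and raises $p_n$, so we may assume that all $\xi_i>0$.

By Cauchy--Schwarz, $D^2\varphi$ is comparable to $\operatorname{diag}(\xi_i^{q-2})$. Hence the points in each box $\{\xi_i\sim2^{-k_i}\}$ form a $\kappa$-convex set after a diagonal change of variables, with $\kappa=\kappa(n,q)$. Localize as in the proof of Theorem \ref{thm:discrete}, with $R$ large. Separate the boxes by Lemma \ref{lem:standard}(d), and apply Theorem \ref{thm:dec} in each box.
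\end{proof}

\section{The almost-orthogonality principle: Proof of Theorem \ref{thm:ortho}}\label{sec:ortho}
\subsection{Ingredients of the proof}
Following \cite{KP}, set
\[W_j:=\bigcup_{y\in O_j}\{(z,t)\in\R^n\times\R:\ t=z\cdot y\},\]
and let $R_j$ be the Fourier projection onto $W_j$.

\begin{lem}\label{lem:supp}
If $\xi,\xi'\in\Lambda_j$ are distinct, then $f_\xi\overline{f_{\xi'}}$ has Fourier support in $W_j$.
\end{lem}
\begin{proof}
Let $(\omega,\tau)\in\theta(\xi,\delta)$ and $(\omega',\tau')\in\theta(\xi',\delta)$, and put $(z,t)=(\omega-\omega',\tau-\tau')$. Then
\begin{align*}
t-v(\xi')\cdot z={}&[\tau-\varphi(\xi)-v(\xi)\cdot(\omega-\xi)]-[\tau'-\varphi(\xi')-v(\xi')\cdot(\omega'-\xi')]\\
&+[\varphi(\xi)-\varphi(\xi')-v(\xi')\cdot(\xi-\xi')]+(v(\xi)-v(\xi'))\cdot(\omega-\xi).
\end{align*}
With $\rho=|\xi-\xi'|\ge4\delta$, this has modulus at most $2\delta^2+\kappa\rho^2+\kappa\rho\delta\le2\kappa\rho^2$. Also $|z|\ge\rho/2$. The point $y=v(\xi')+(t-v(\xi')\cdot z)z/|z|^2$ therefore satisfies $t=z\cdot y$ and $|y-v(\xi')|\le4\kappa\rho$. Hence $y\in O_j$.
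\end{proof}

\begin{lem}\label{lem:proj}
We have $\sum_j\mathbf 1_{W_j}\le E$ almost everywhere. For $1<s<\infty$, the norm of $R_j$ on $L^s$ is bounded in terms of $n$ and $s$.
\end{lem}
\begin{proof}
If $z\ne0$, then $(z,t)\in W_j$ exactly when the hyperplane $\{y:z\cdot y=t\}$ meets $O_j$. This proves the first claim. The complement of $W_j$ is the disjoint union of the set where $t>z\cdot y$ for all vertices $y$ of $O_j$ and the set where $t<z\cdot y$ for all vertices. Each is an intersection of $2^n$ half-spaces. The second claim thus follows from the boundedness of the Hilbert transform.
\end{proof}

\subsection{Completion of the proof}
Put $G_j=|f_{\Lambda_j}|^2-\sum_{\xi\in\Lambda_j}|f_\xi|^2$. By Lemma \ref{lem:supp}, $G_j=R_jG_j$. Consider the inequality
\[\Bigl\|\sum_jR_jg_j\Bigr\|_s\le A_s\Bigl(\frac1r\sum_j\norm{g_j}_s^s\Bigr)^{1/s}.\]
By Lemma \ref{lem:proj}, it holds with $A_s\le C_sr$ for all $1<s<\infty$, and with $A_2=(Er)^{1/2}$ by Plancherel's theorem. Interpolation gives $A_{p/2}\les E^\sigma r^{1-\sigma}$ for some $\sigma\in(0,\frac12]$. Take $g_j=G_j$, and estimate $\norm{G_j}_{p/2}$ and $\norm{\sum_\xi|f_\xi|^2}_{p/2}$ by the triangle inequality. \qed

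\section{Proof of Theorem \ref{thm:dec}, Part 1: Extremal families}\label{sec:ext}
The case $p=2$ is Plancherel's theorem, so fix $2<p\le p_n$. We argue by induction on $n$. Thus we assume the theorem in dimension $n-1$, for this $p$ and every $\kappa$. In dimension $0$ a family has one element and there is nothing to prove.

\subsection{Geometric preliminaries}
We use three consequences of \eqref{convex}. First, adding the lower bounds for $(\xi,\xi')$ and $(\xi',\xi)$ gives
\begin{equation}\label{monotone}
(v(\xi)-v(\xi'))\cdot(\xi-\xi')\ge2\kappa^{-1}|\xi-\xi'|^2.
\end{equation}

Second, if $|\xi-\xi'|\les\ell$ and $\delta\les\ell$, then $\theta(\xi',\delta)\subset\theta(\xi,O(\ell))$. For each cube $I$ meeting $\Lambda$, fix a point $\xi_I\in\Lambda\cap I$. As $I$ ranges over the dyadic cubes of a fixed side $\ell\gtrsim\delta$, the functions $f_I$ then form a loose family at scale $\ell$.

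Third, families can be rescaled. The map
\[(\omega,\tau)\longmapsto\bigl((\omega-\omega_0)/\ell,\ (\tau-v_0\cdot\omega)/\ell^2\bigr)\]
takes a family at scale $\delta$ to one at scale $\delta/\ell$. It preserves $\kappa$ and replaces $v$ by $(v-v_0)/\ell$. We transform the functions so as to preserve their $L^p$ norms. The part of a family inside a cube can therefore be \emph{normalized}, meaning that $\Lambda\subset[0,1)^n$ and $|v|\les1$. In a normalized family, $\theta(\xi,\ell)$ has diameter $O(\ell)$ for $\ell\les1$.

\begin{lem}\label{lem:narrow}
Consider a loose family at scale $\delta$ with $N$ elements. If $v(\Lambda)$ lies within $O(\delta)$ of a hyperplane, then $\norm{f_\Lambda}_p\les_\epsilon N^\epsilon(\sum_\xi\norm{f_\xi}_p^2)^{1/2}$.
\end{lem}
\begin{proof}
After a rotation and the subtraction of a constant from $v$, we have $|v_1|\les\delta$. Splitting $\Lambda$ into $O(1)$ parts, we may assume that it is $C\delta$-separated with $C$ large. Let $\pi$ delete the first coordinate. For distinct points at distance $\rho$, \eqref{monotone} gives
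\[2\kappa^{-1}\rho^2\le O(\delta\rho)+\kappa\rho\,|\pi\xi-\pi\xi'|,\]
so $|\pi\xi-\pi\xi'|\ge\kappa^{-2}\rho$. Deleting the first coordinate changes the middle term of \eqref{convex} by $O(\delta\rho)$. Hence $\pi\Lambda$, with the data $\varphi$ and $\pi v$, is $2\kappa^5$-convex.

Since $v_1(\xi)(\omega_1-\xi_1)=O(\delta^2)$ on each cap, the functions $f_\xi(x_1,\cdot)$ form a loose family in dimension $n-1$ for every $x_1$. Apply the induction hypothesis, integrate in $x_1$, and use Minkowski's inequality.
\end{proof}

\subsection{Extremal sequences}
Fix $\kappa$. Let $D(N)\le N^{1/2}$ be the best decoupling constant for families with at most $N$ elements, and set
\[\eta:=\limsup_{N\to\infty}\frac{\log D(N)}{\log N},\qquad\beta:=\frac12+\eta.\]
From now on we assume that $\eta>0$ and seek a contradiction.

We work with sequences of families in which $N=\#\Lambda\to\infty$ and $\norm{f_\xi}_p\le1$ for all $\xi$. We suppress the index and pass to subsequences freely. The notation $Y\lea Z$ means $Y\le N^{o(1)}Z$, and $Y\approx Z$ means $Y\lea Z\lea Y$. The $o(1)$ may depend on parameters that are fixed along the sequence, but it is uniform over points, cubes and subsets. In particular,
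\begin{equation}\label{upper}
\norm{f_A}_p\lea(\#A)^\beta\qquad\text{for all }A\subset\Lambda.
\end{equation}
We call $\Lambda$ \emph{extremal} if $\norm{f_\Lambda}_p\gea N^\beta$.

Extremal sequences exist. Otherwise, for some $0<c<\eta$, we would have $\norm{f_\Lambda}_p\les N^{\beta-c}\max_\xi\norm{f_\xi}_p$ for all families. Given any family, we could then discard the terms smaller than $1/N$ times the largest and sort the rest dyadically by norm. This would give $D(N)\les N^{\eta-c}\log N$, which is false.

By \eqref{upper}, a subset $A$ with $\norm{f_A}_p\gea N^\beta$ has $\#A\approx N$ and is extremal. So if an extremal family is split into $N^{o(1)}$ parts, then one part is extremal.

\subsection{Profiles}
Let $\Lambda$ be normalized, and let $T\to\infty$ along the sequence. For rational $t\ge0$, a \emph{$t$-cube} is a dyadic cube of side $2^{-\lfloor tT\rfloor}$ that meets $\Lambda$. We say that $\Lambda$ has \emph{profile} $h$ if, for each rational $t\ge0$, every $t$-cube contains $\approx N^{1-h(t)}$ points of $\Lambda$. There are then $\approx N^{h(t)}$ such cubes.

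The function $h$ is nondecreasing, $h(0)=0$ and $h\le1$. If $h(t)<1$, then the $t$-cubes have side larger than $\delta$ for large $N$. The following uniformization is standard; compare \cite{KS}.

\begin{lem}\label{lem:uniform}
The set $\Lambda$ splits into $N^{o(1)}$ parts in such a way that any choice of a part with $\approx N$ points has a profile along a subsequence.
\end{lem}
\begin{proof}
Enumerate the nonnegative rationals and take the first $k=\lfloor\log\log N\rfloor$ of them. Starting with the largest such $t$, sort the $t$-cubes by the dyadic size of the number of points they contain. Within each resulting part, repeat with the next largest $t$, and so on. Later steps do not divide the cubes of earlier steps. This produces at most $(1+\log_2N)^k=N^{o(1)}$ parts, and a diagonal subsequence makes all the exponents converge.
\end{proof}

\section{Proof of Theorem \ref{thm:dec}, Part 2: The profile can only jump}\label{sec:profile}
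Throughout this section, $\Lambda$ is extremal and has profile $h$.

Suppose that $a\ge0$ is rational and $h(a)<1$. Write
\[M:=N^{1-h(a)},\qquad H(t):=h(a+t)-h(a).\]
Decoupling into $a$-cubes gives $\norm{f_\Lambda}_p\lea N^{\beta h(a)}\max_Q\norm{f_Q}_p$. Hence some $a$-cube $Q$ satisfies
\begin{equation}\label{rebase}
\norm{f_Q}_p\gea M^\beta.
\end{equation}
In the next two propositions we work inside $Q$, after normalizing it. We refer to the $(a+t)$-cubes in $Q$ as cubes of \emph{level $t$}. They have side comparable to $2^{-tT}$, there are $\approx N^{H(t)}$ of them, and each contains $\approx MN^{-H(t)}$ points.

We also use the local norms
\[\norm{g}_{x,R}:=R^{-(n+1)/p}\norm{g\,\chi((\cdot-x)/R)}_p,\qquad\int\norm{g}_{x,R}^p\,dx=\norm{\chi}_p^p\norm{g}_p^p.\]
If $R=\ell^{-2}\ge1$, multiplication by $\chi((\cdot-x)/R)$ takes a normalized loose family at scale $\ell$ to another one. Decoupling inequalities at scale $\ell$ therefore hold for these norms as well.

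\subsection{Plateaus}
\begin{prop}\label{prop:plateau}
There are no rationals $a\ge0$ and $b>0$ such that
\[h(a)<h(a+b)=h(a+2b)<1.\]
\end{prop}
\begin{proof}
Suppose otherwise. Put $\ell=2^{-bT}$, $r=N^{H(b)}$ and $m=M/r$. Both $r$ and $m$ are positive powers of $N$.

Each cube $I$ of level $b$ contains $N^{o(1)}$ cubes of level $2b$. So we can split $\Lambda\cap Q$ into $N^{o(1)}$ parts, in each of which the points in any one $I$ have diameter $O(\ell^2)$. We keep a part for which \eqref{rebase} still holds. By \eqref{upper}, $\norm{f_I}_p\lea m^\beta$.

Let $O_I$ be the cube of side $\ell$ centred at $v(\xi_I)$. As long as some hyperplane meets more than $r^{1-\eta/2}$ of the remaining $O_I$, remove the corresponding cubes $I$ as one group. This stops after $\lea r^{\eta/2}$ steps. By Lemma \ref{lem:narrow} at scale $\ell$, each group has norm $\lea r^{1/2}m^\beta$. The groups together therefore contribute
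\begin{equation}\label{groups}
\lea r^{\eta/2}r^{1/2}m^\beta=r^{-\eta/2}M^\beta.
\end{equation}

Let $g=\sum_If_I$ be the sum over the remaining cubes, and let $R=\ell^{-2}$. The Fourier support of each $f_I$ has diameter $O(1/R)$. Local decoupling and Lemma \ref{lem:standard}(a) give
\[\norm{g}_{x,R}^2\lea r^{2\eta}\sum_I\norm{f_I}_{x,R}^2\les r^{2\eta}\sum_I|f_I|^2*w_R(x).\]
Take $L^{p/2}$ norms in $x$. For large $N$ the cubes $O_I$ are admissible in Theorem \ref{thm:ortho}, with $E\le r^{1-\eta/2}$. Thus
\begin{align*}
\norm{g}_p^2\lea r^{2\eta}\Bigl\|\sum_I|f_I|^2\Bigr\|_{p/2}&\lea r^{2\eta}\bigl(M+r^{1-\eta\sigma/2}m^{2\beta}\bigr)\\
&=M^{2\beta}\bigl(m^{-2\eta}+r^{-\eta\sigma/2}\bigr).
\end{align*}
Together with \eqref{groups}, this contradicts \eqref{rebase}.
\end{proof}

\subsection{Intervals of growth}
\begin{prop}\label{prop:growth}
Let $a\ge0$ and $b>0$ be rational, let $k_0\ge1$, and set $t_k=(2^{k+1}+1)b$. If $H(b)>0$ and $h(a+t_{k_0})<1$, then
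\begin{equation}\label{growth}
\eta\sum_{k=0}^{k_0-1}2^{-k-1}H(t_k)\le(n+4)H(3b).
\end{equation}
\end{prop}
\begin{proof}
Put $\ell=2^{-bT}$ and $R=\ell^{-2}$. Let $m_k\approx N^{H(t_k)}$ be the number of cubes of level $t_k$. Since $t_0=3b$, there are at most $m_0$ cubes $I$ of level $b$.

\smallskip\noindent\emph{Step 1: Reduction to transverse cubes.}
Given $x$, call $I$ \emph{significant} if $\norm{f_I}_{x,R}\ge m_0^{-1}\max_{I'}\norm{f_{I'}}_{x,R}$. The other cubes together contribute at most this maximum. Let $C_0$ be a large constant. If the points $v(\xi_I)$, for $I$ significant, lie within $C_0\ell$ of a hyperplane, then Lemma \ref{lem:narrow} gives
\[\norm{f_Q}_{x,R}\lea\Bigl(\sum_I\norm{f_I}_{x,R}^2\Bigr)^{1/2}.\]
By Minkowski's inequality and \eqref{upper}, the right side has $L^p(dx)$ norm $\lea M^\beta N^{-\eta H(b)}$. This is negligible compared with \eqref{rebase}.

Otherwise, choose significant cubes $I_1,\dots,I_{n+1}$ for which the simplex with vertices $v(\xi_{I_i})$ has maximal volume. All its heights exceed $C_0\ell$, because no significant point is farther from the hyperplane of a facet than the opposite vertex is. By the triangle inequality, there are cubes $P_i\subset I_i$ of level $t_0$ such that
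\[\norm{f_Q}_{x,R}\le m_0^2\prod_i\norm{f_{I_i}}_{x,R}^{\frac1{n+1}}\le m_0^3\prod_i\norm{f_{P_i}}_{x,R}^{\frac1{n+1}}.\]
There are at most $m_0^{n+1}$ tuples $(P_i)$. By \eqref{rebase}, one of these transverse tuples satisfies
\begin{equation}\label{broad}
M^\beta\lea m_0^{n+4}\Bigl\|\prod_i\norm{f_{P_i}}_{x,R}^{\frac1{n+1}}\Bigr\|_{L^p(dx)}.
\end{equation}

\smallskip\noindent\emph{Step 2: A change of variables.}
Let $L$ be the matrix with columns $(-v(\xi_{I_i}),1)$. The entries of $L^{-1}(-y,1)$ are the barycentric coordinates of $y$ in our simplex. Hence $\norm{L}\les1$ and $\norm{L^{-1}}\les(C_0\ell)^{-1}$. For a cube $J\subset P_i$ of level $t_k$, $k\le k_0$, define
\[g_J(y)=|\det L|^{1/p}f_J(Ly),\qquad u_J=L^{-1}(-v(\xi_J),1).\]
Then $\norm{g_J}_p=\norm{f_J}_p$ and $|u_J-e_i|\les C_0^{-1}$. We fix $C_0$ so large that Lemma \ref{lem:inflate} applies to these directions.

Set $\vartheta_k=2^{-t_kT}$, $R_k=\vartheta_k^{-2}$ and $R_{-1}=\ell^{-3}$. Note that $1/R_k=\ell\vartheta_{k+1}$ for $k\ge0$. The Fourier support of $g_J$ lies in $L^{\mathsf T}\theta(\xi_J,O(\vartheta_k))$. Consequently:
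\begin{enumerate}[(i)]
\item the Fourier support of $g_{P_i}$ has diameter $O(1/R_{-1})$;
\item if $J$ has level $t_k$, then $\zeta\cdot u_J$ varies by $O(1/R_k)$ on the Fourier support of $g_J$;
\item as $J$ ranges over level $t_{k+1}$, the $1/R_k$-neighbourhoods of the Fourier supports of the $g_J$ have bounded overlap.
\end{enumerate}

\smallskip\noindent\emph{Step 3: Iteration.}
Define $q$ by $\frac1q=\frac12(\frac12+\frac1p)$. For $s\in\{2,q,p\}$ and $\rho>0$, set
\[\Gamma_s(k,\rho):=m_k^{1/2}\Bigl\|\prod_{i=1}^{n+1}\Bigl(\frac1{m_k}\sum_{J\subset P_i}|g_J|^s*w_\rho\Bigr)^{\frac1{(n+1)s}}\Bigr\|_p,\]
where $J$ has level $t_k$. Each inner expression is an integral against a measure of mass at most $1$. So H\"older's inequality and \eqref{upper} give
\begin{equation}\label{holder}
\Gamma_2\le\Gamma_q\le(\Gamma_2\Gamma_p)^{1/2},\qquad\Gamma_2\le\Gamma_p\lea m_k^{1/2}(M/m_k)^\beta=M^\beta m_k^{-\eta}.
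\end{equation}
The assumption $p\le p_n$ is equivalent to $p/((n+1)q)\le1/n$. Thus (ii) and Lemma \ref{lem:inflate} yield
\[\Gamma_q(k,R_{k-1})\les\Gamma_q(k,R_k).\]
By (iii) and Lemma \ref{lem:standard}(b), $\Gamma_2(k,R_k)\les\Gamma_2(k+1,R_k)$. Combining these with \eqref{holder},
\[\Gamma_2(k,R_{k-1})\lea\Gamma_2(k+1,R_k)^{1/2}\bigl(M^\beta m_k^{-\eta}\bigr)^{1/2}.\]
We iterate this $k_0$ times and bound the last term by $M^\beta$, using \eqref{holder}. The result is
\begin{equation}\label{iterated}
\Gamma_2(0,R_{-1})\lea M^\beta\prod_{k<k_0}m_k^{-\eta2^{-k-1}}.
\end{equation}
Finally, $|L^{-1}z|/R_{-1}\les|z|/R$ for all $z$. By (i) and Lemma \ref{lem:standard}(a),
\[\norm{f_{P_i}}_{Ly,R}\les|\det L|^{-1/p}\bigl(|g_{P_i}|^2*w_{R_{-1}}(y)\bigr)^{1/2}.\]
The norm in \eqref{broad} is therefore $\les\Gamma_2(0,R_{-1})$. Comparing the exponents of $N$ in \eqref{broad} and \eqref{iterated} proves \eqref{growth}.
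\end{proof}

\subsection{Combining the two estimates}
\begin{cor}\label{cor:jump}
There is at most one rational $t$ with $0<h(t)<1$.
\end{cor}
\begin{proof}
Suppose that $0<h(y_0)\le h(y_1)<1$ for rationals $y_0<y_1$. We first claim that $h$ is strictly increasing on $[y_0,y_1]$. If not, it has a constant value $c\in(0,1)$ on some interval $(z,z')$, where $z=\inf\{t:h(t)=c\}$. Take a rational $a$ slightly smaller than $z$, or $a=0$ if $z=0$. Then take a rational $b$ with $z<a+b<a+2b<z'$. This contradicts Proposition \ref{prop:plateau}.

Let $y=(y_0+y_1)/2$ and $\Delta=h(y)-h((y_0+y)/2)>0$. Given $k_0$, let $K=2(2^{k_0+1}+1)$ and $b=(y-y_0)/K$. Proposition \ref{prop:growth} applies at each $a_j=y_0+jb$, $0\le j<K$. For an integer $1\le m\le K/2$, the sum
\[\sum_{j=0}^{K-1}\bigl(h(a_j+mb)-h(a_j)\bigr)=\sum_{i=0}^{m-1}\bigl(h(y+ib)-h(y_0+ib)\bigr)\]
lies between $m\Delta$ and $m$. Summing \eqref{growth} over $j$ therefore gives $\eta k_0\Delta\le3(n+4)$. This is false for large $k_0$.
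\end{proof}

\section{Proof of Theorem \ref{thm:dec}, Part 3: Excluding a jump}\label{sec:scale}
Different parts of $\Lambda$ may branch at unrelated scales. We must first find one scale that is relevant for a whole extremal subset. A dyadic cube has \emph{generation} $s$ if its side is $2^{-s}$.

\subsection{Ingredients of the proof}
Put $\gamma=\frac12+\frac\eta2$. Given an extremal $\Lambda$, choose a nonempty subset $A$ that maximizes $\norm{f_A}_p/(\#A)^\gamma$. The maximum is $\gea N^{\eta/2}$, so by \eqref{upper} this subset has $\approx N$ points and is extremal. Replacing $\Lambda$ by it, we may assume whenever convenient that
\begin{equation}\label{saturated}
\norm{f_A}_p\le(\#A/N)^\gamma\norm{f_\Lambda}_p\qquad\text{for all }A\subset\Lambda.
\end{equation}
For $A,B\subset\Lambda$, define
\[\cB(A,B):=\norm{\min(|f_A|,|f_B|)}_p.\]
This is subadditive under disjoint unions in each argument.

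\begin{lem}\label{lem:pair}
Assume \eqref{saturated}. Let $A_1,\dots,A_K$ be disjoint subsets of $\Lambda$, each with at most $\epsilon N$ points. Suppose that each index is assigned at most $C_1$ neighbours, including itself. Then
\[\Bigl\|\sum_jf_{A_j}\Bigr\|_p\le(C_1+1)\epsilon^{\gamma-1/p}\norm{f_\Lambda}_p+K^4\max_{i,j}\cB(A_i,A_j),\]
where the maximum is over pairs in which $j$ is not a neighbour of $i$.
\end{lem}
\begin{proof}
At a given point, let $|f_{A_i}|$ be the largest term. If $|f_{A_j}|\le|f_{A_i}|/K$ for every non-neighbour $j$, then the sum has modulus at most $(C_1+1)|f_{A_i}|$. Otherwise it is at most $K^2\min(|f_{A_i}|,|f_{A_j}|)$ for some non-neighbour $j$. It remains to note that $\sum_i\norm{f_{A_i}}_p^p\le\epsilon^{\gamma p-1}\norm{f_\Lambda}_p^p$, by \eqref{saturated}.
\end{proof}

Let $\alpha=\min(2,p/2)$, so that $p-\alpha>1$ and $\alpha/p\ge1/3$. Suppose that $\mu$ is a symmetric probability measure with $|f_B|^{p-\alpha}\les|f_B|^{p-\alpha}*\mu$. Then the inequalities of Jensen and H\"older give
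\begin{equation}\label{bilinear}
\cB(A,B)^p\les\int\bigl(|f_A|^\alpha*\mu\bigr)|f_B|^{p-\alpha}\le\norm{|f_A|^2*\mu}_{p/2}^{\alpha/2}\norm{f_B}_p^{p-\alpha}.
\end{equation}
This way of using one factor to average the other is familiar from Li's bilinear proof of parabola decoupling \cite{Li}.

Finally, given a list of $N$ real numbers, its \emph{$\epsilon$-quantiles} are every $\lfloor\epsilon N\rfloor$-th entry in increasing order. There are $O(1/\epsilon)$ of them. An interval that contains no quantile contains at most $\epsilon N$ entries of the list.

\subsection{A common scale}
\begin{prop}\label{prop:common}
Let $\lambda=\eta/10$, and let $\Lambda$ be normalized and extremal. There are an extremal subset $\Lambda'$ with $\approx N$ points and an integer $s$ such that
\begin{enumerate}[(a)]
\item each cube of generation $s$ contains $\lea N^{1-\lambda}$ points of $\Lambda'$;
\item $\Lambda'$ meets $\lea N^{1-\lambda}$ cubes of generation $s-1$.
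\end{enumerate}
\end{prop}
\begin{proof}
Assume \eqref{saturated}. For $\xi\in\Lambda$, let $s_1(\xi)$ be the first generation at which the cube containing $\xi$ has at most $N^{1-\lambda}$ points. Define $s_2(\xi)\ge s_1(\xi)$ in the same way, with $N^\lambda$ in place of $N^{1-\lambda}$. Properties (a) and (b) hold whenever $s\in[s_1(\xi),s_2(\xi)]$ for all $\xi\in\Lambda'$.

Fix a small $\epsilon>0$, and consider the $\epsilon$-quantiles of the numbers $s_1(\xi)$. Let $\Lambda^*$ be the set of $\xi$ for which $[s_1(\xi),s_2(\xi)]$ contains no quantile. Divide $\Lambda^*$ into $O(1/\epsilon)$ groups, according to the complementary interval of the quantiles that contains $[s_1(\xi),s_2(\xi)]$. Each group has at most $\epsilon N$ points.

Any two distinct groups can be labelled $A$ and $B$ so that, for some quantile $t$, we have $s_2<t$ on $A$ and $s_1>t$ on $B$. Then $B$ is covered by at most $N^\lambda$ cubes of generation $t$, and $2^{-t}\ge\delta$. Each cube $Q$ of that generation contains at most $N^\lambda$ points of $A$. With $\mu=w_{2^t}$, Lemma \ref{lem:standard}(b) gives
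\[\norm{|f_A|^2*\mu}_{p/2}\les\sum_Q\#(A\cap Q)^2\le N^{1+\lambda}.\]
By Lemma \ref{lem:standard}(a), we may apply \eqref{bilinear} to each piece $B\cap Q$. Summing over these pieces,
\[\cB(A,B)\lea N^{\lambda+\beta-\frac\alpha p(\eta-\lambda/2)}\le N^{\beta-\eta/5}.\]
Lemma \ref{lem:pair}, with $C_1=1$, now shows that $\norm{f_{\Lambda^*}}_p\le\frac12\norm{f_\Lambda}_p$ for small $\epsilon$ and large $N$. Thus $\Lambda\setminus\Lambda^*$ is extremal. Assign to each of its points a quantile in $[s_1(\xi),s_2(\xi)]$. One of the resulting $O(1/\epsilon)$ classes is the required $\Lambda'$.
\end{proof}

\subsection{A separated pair}
\begin{prop}\label{prop:separated}
Let $\Lambda$ be extremal. There are $A,B\subset\Lambda$ and an integer $s_0$ such that each of $A$ and $B$ lies in one cube of generation $s_0$, and
\[\cB(A,B)\gea N^\beta,\qquad|\xi-\xi'|\sim2^{-s_0}\quad\text{for all }\xi\in A,\ \xi'\in B.\]
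\end{prop}
\begin{proof}
Assume \eqref{saturated} and fix a small $\epsilon>0$. Cover $\Lambda$ by the maximal dyadic cubes $Q$ for which $100Q$ contains at most $\epsilon N$ points. By maximality, $201Q$ contains more than $\epsilon N$ points.

Call $Q$ and $Q'$ neighbours if $3Q$ meets $3Q'$. The sides of neighbours differ by a factor of less than $8$. Indeed, if $Q'$ were smaller by a factor of $8$ or more, we would have $201Q'\subset100Q$. Hence each cube has $O(1)$ neighbours, uniformly in $\epsilon$.

Let $Z$ be the Cartesian product of the sets of $\epsilon$-quantiles of the $n$ coordinates of $\Lambda$. Then $\#Z\les\epsilon^{-n}$, and we can assign to each $Q$ a point $z\in Z\cap201Q$. Only $O(1)$ of the cubes assigned to $z$ have $z\in3Q$. Each of the others lies at a distance from $z$ comparable to its side, and there are $O(1)$ of each side.

Call $Q$ \emph{light} if it contains at most $\epsilon'N$ points. For each $z$, set aside the at most one point of $\Lambda$ at distance less than $2\delta$ from $z$. Lemma \ref{lem:standard}(d) and \eqref{saturated} then give
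\[\Bigl\|\sum_{Q\text{ light}}f_Q\Bigr\|_p\les\epsilon^{-n}\bigl((\epsilon')^{\gamma-1/2}\norm{f_\Lambda}_p+1\bigr).\]
For $\epsilon'$ small in terms of $\epsilon$, and $N$ large, this is at most $\frac12\norm{f_\Lambda}_p$.

At most $1/\epsilon'$ cubes are not light. By Lemma \ref{lem:pair}, two of them that are not neighbours satisfy $\cB(\Lambda\cap Q,\Lambda\cap Q')\gea N^\beta$. Their distance is at least the larger of their sides. Choose $s_0$ with $2^{-s_0}\le\operatorname{dist}(Q,Q')<2^{1-s_0}$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:dec}}
Let $j$ be the least integer for which there is an extremal sequence whose sets $\Lambda$ lie within $O(\delta)$ of affine $j$-planes $V$. Here $\delta$ is the scale of the family, and the implicit constant is fixed along the sequence. Clearly $j\le n$. Also $j\ge1$, because $\Lambda$ is $4\delta$-separated and $N\to\infty$. We take such a sequence and construct one with $j-1$ in place of $j$.

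Normalize $\Lambda$, apply Proposition \ref{prop:common}, and then apply Proposition \ref{prop:separated} to $\Lambda'$. This gives $s$, $s_0$, $A$ and $B$. Set $T=s-s_0$. Since $\#A\approx N$, Proposition \ref{prop:common}(a) forces $T\to\infty$. Rescale by $2^{s_0}$, so that $A$ and $B$ lie in unit dyadic cubes, their mutual distances are comparable to $1$, and $|v|\les1$ on $A\cup B$. We continue to write $\delta$ and $V$ for the new scale and plane.

By Lemma \ref{lem:uniform} and subadditivity, we may shrink $A$ and $B$ so that both have profiles with respect to $T$, while
\begin{equation}\label{pair-large}
\cB(A,B)\gea N^\beta.
\end{equation}
Both sets are extremal. By Proposition \ref{prop:common}, each profile satisfies $h(t)\le1-\lambda$ for $t<1$ and $h(t)\ge\lambda$ for $t>1$. By monotonicity and Corollary \ref{cor:jump},
\[h(t)=0\quad(t<1),\qquad h(t)=1\quad(t>1).\]

Put $\ell=2^{-3T/4}$ and $\vartheta=\max(\delta,2^{-5T/4})$. Then $\ell^2\le\vartheta\les\ell$. Since $h(3/4)=0$ and $h(5/4)=1$, one more splitting into $N^{o(1)}$ parts lets us assume that $A$ and $B$ have diameter $O(\ell)$ and are $4\vartheta$-separated, with \eqref{pair-large} still valid. In particular, $A$ may be regarded as a family at scale $\vartheta$.

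Pick $\xi_A\in A$ and $\xi_B\in B$, and set
\[u=(-v(\xi_B),1),\qquad e=v(\xi_A)-v(\xi_B).\]
On the Fourier support of $f_B$, the quantity $(\omega,\tau)\cdot u$ varies by $O(\ell^2)=O(\vartheta)$. For $\xi\in A$, the Fourier support of $f_\xi$ lies in $\theta(\xi_A,O(\ell))$. On that support, therefore,
\[(\omega,\tau)\cdot u=c+e\cdot\xi+O(\vartheta),\]
where $c$ does not depend on $\xi$. Cut $A$ into the slices
\[A_i=\{\xi\in A:\ i\vartheta\le e\cdot\xi<(i+1)\vartheta\}.\]
By Lemma \ref{lem:standard}(c), inequality \eqref{bilinear} applies with $\mu=\nu_{u,1/\vartheta}$, and $|f_A|^2*\mu\les\sum_i|f_{A_i}|^2*\mu$. From \eqref{pair-large} and \eqref{upper} we obtain
\[\sum_i\norm{f_{A_i}}_p^2\gea N^{1+2\eta}.\]
Some nonempty slice thus satisfies $\norm{f_{A_i}}_p^2\gea N^{2\eta}\#A_i$. By \eqref{upper}, this slice has $\approx N$ points and is extremal.

By \eqref{monotone}, $e\cdot(\xi_A-\xi_B)\gtrsim1$. Moreover $|e|\les1$, and $\xi_A-\xi_B$ is within $O(\delta)=o(1)$ of a vector parallel to $V$. The component of $e$ parallel to $V$ therefore has length comparable to $1$. It follows that $A_i$ lies within $O(\vartheta)$ of the $(j-1)$-plane $V\cap\{e\cdot\xi=i\vartheta\}$. Since $A_i$ is an extremal family at scale $\vartheta$, this contradicts the minimality of $j$. Hence $\eta=0$. \qed

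\appendix
\section{Auxiliary lemmas}\label{sec:appendix}
\subsection{Weights and orthogonality}
Fix a Schwartz function $\chi$ on $\R^{n+1}$, with Fourier support in the unit ball, such that $|\chi|\ge1$ on the unit ball. Let $K_0=10(n+1)$. Let $w_R$ be the probability density on $\R^{n+1}$ proportional to $(1+|x|/R)^{-K_0}$. Then $w_R*w_{R'}\les w_{R'}$ for $R\le R'$. For a vector $u$, let $\nu_{u,R}$ be the image under $t\mapsto Rtu$ of the probability density on $\R$ proportional to $(1+|t|)^{-K_0}$.

\begin{lem}\label{lem:standard}
Let $g$ and $g_k$ be Schwartz functions.
\begin{enumerate}[(a)]
\item If the Fourier support of $g$ has diameter $O(1/R)$ and $1\le s<\infty$, then $|g(x+z)|^s\les_s(1+|z|/R)^{K_0}\,|g|^s*w_R(x)$.
\item If the $1/R$-neighbourhoods of the Fourier supports of the $g_k$ have bounded overlap, then $|\sum_kg_k|^2*w_R\les\sum_k|g_k|^2*w_R$.
\item Part (b), and part (a) with $z=0$, hold with $\nu_{u,R}$ in place of $w_R$. The hypotheses are then imposed on the images of the Fourier supports under $\zeta\mapsto\zeta\cdot u$.
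\item If $g_k$ has Fourier support in $\{(\omega,\tau):|\omega-z|\sim2^{-k}\}$ and $2\le p<\infty$, then $\norm{\sum_kg_k}_p\les(\sum_k\norm{g_k}_p^2)^{1/2}$. The same holds for $k\in\mathbb Z^n$ and supports in $\{|\omega_i|\sim2^{-k_i}\text{ for all }i\}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), write $g=g*\psi$ with $|\psi|\les w_R$, and apply Jensen's inequality. For (b), Plancherel's theorem gives the estimate with the weight $R^{-n-1}|\chi(\cdot/R)|^2$, and the convolution of this weight with $w_R$ is comparable to $w_R$. For (c), apply the one-dimensional versions on lines parallel to $u$. Part (d) follows from the Littlewood--Paley inequalities \cite[Chapter IV]{St} and Minkowski's inequality.
\end{proof}

\subsection{Ball inflation without loss}
We use Guth's endpoint form \cite{Guth} of the multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT}. It states that there is $c_n>0$ with the following property. For $1\le i\le n+1$, let $\mathcal T_i$ be a finite collection of infinite tubes of radius $1$ in $\R^{n+1}$, with direction vectors within $c_n$ of $e_i$. Then
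\[\int\prod_i\Bigl(\sum_{U\in\mathcal T_i}\mathbf 1_U\Bigr)^{1/n}\les\prod_i(\#\mathcal T_i)^{1/n}.\]
By scaling, repetition of tubes and monotone convergence, this implies
\begin{equation}\label{MK}
\int\prod_i\Bigl(\sum_{J\in\mathcal J_i}\Psi_J\Bigr)^{1/n}\les\prod_i\Bigl(\sum_{J\in\mathcal J_i}\int_{u_J^\perp}\Psi_J\Bigr)^{1/n}.
\end{equation}
Here the sets $\mathcal J_i$ are finite, each $\Psi_J\ge0$ is lower semicontinuous and constant along $u_J$, and $|u_J-e_i|\le c_n$ for $J\in\mathcal J_i$. The next lemma is the ball inflation step of \cite{BD2}, in a form that loses nothing in the scales.

\begin{lem}\label{lem:inflate}
Let $u_J$ be as above, and let $R\le R'$, $q\ge1$ and $0<\varrho\le1/n$. Suppose that $\zeta\cdot u_J$ varies by $O(1/R')$ on the Fourier support of $g_J$. Then
\[\int\prod_i\Bigl(\sum_{J\in\mathcal J_i}|g_J|^q*w_R\Bigr)^\varrho\les_q\int\prod_i\Bigl(\sum_{J\in\mathcal J_i}|g_J|^q*w_{R'}\Bigr)^\varrho.\]
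\end{lem}
\begin{proof}
Put $G_J=|g_J|^q*w_R$. By Lemma \ref{lem:standard}(c), $G_J\les G_J*\nu_{u_J,R'}$. Hence, for $x$ in the ball $B=B(x_0,R')$,
\[G_J(x)\les\Psi_J(x):=(R')^n\int_\R G_J(x-tu_J)\,w_{R'}(x_0-x+tu_J)\,dt.\]
The function $\Psi_J$ is constant along $u_J$, and
\[\int_{u_J^\perp}\Psi_J\les(R')^n\,G_J*w_{R'}(x_0)\les(R')^n\,|g_J|^q*w_{R'}(x_0).\]
Thus \eqref{MK} gives
\[\frac1{|B|}\int_B\prod_i\Bigl(\sum_{J\in\mathcal J_i}G_J\Bigr)^{1/n}\les\prod_i\Bigl(\sum_{J\in\mathcal J_i}|g_J|^q*w_{R'}(x_0)\Bigr)^{1/n}.\]
By Jensen's inequality the same holds with $\varrho$ in place of $1/n$. Now integrate in $x_0$.
\end{proof}

\end{document}
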